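\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Resonances on hyperbolic manifolds with rational cusps]
{A short proof of the sharp resonance bound on hyperbolic manifolds with rational cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Gamma\backslash\hh^{n+1}$ be geometrically finite, with parabolic subgroups
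conjugate to lattices of translations. We give a short proof of Guillarmou's theorems
that the resolvent of $X$ is meromorphic in $\cc$ and has $O(R^{n+2})$ poles in a disc of
radius $R$. The proof uses one uncorrected parametrix and one Fredholm determinant
for the whole plane, and it yields the sharp bound $O(R^{n+1})$.
\end{abstract}
\maketitle

\section{Introduction}

This note gives a short proof of the two main theorems of Guillarmou \cite{G}. They
concern geometrically finite hyperbolic manifolds whose cusps are generated by
translations, and they assert that the resolvent of the Laplacian continues
meromorphically to the plane and that its poles obey a polynomial counting bound. Our
argument also lowers the exponent in this bound to the optimal one.

When there are no cusps, the continuation is due to Mazzeo and Melrose \cite{MM}.
Guillop\'e and Zworski \cite{GZ2} made the construction explicit in constant curvature
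and obtained the bound $O(R^{n+2})$. In that setting the sharp bound $O(R^{n+1})$ comes from
the work of Patterson--Perry \cite{PP}, Cuevas--Vodev \cite{CV} and Borthwick \cite{B}.
For surfaces with cusps it is in \cite{GZ1}. Cusps of non-maximal rank were studied by
Froese--Hislop--Perry \cite{FHP} and Perry \cite{P} before \cite{G}. Later, Guillarmou and
Mazzeo \cite{GM} continued the resolvent on every geometrically finite hyperbolic
manifold. The closest work to ours is that of Borthwick and Guillarmou \cite{BG}. Under a
Diophantine condition, which holds for our cusps, they proved the bound
$O(R^{n+1}(\log R)^{n+2})$. They left open, even for rational cusps, whether the logarithm
can be removed.

Let $\Gamma$ be a discrete torsion-free group of isometries of $\hh^{n+1}$ and let
$\Delta_X\geq 0$ be the Laplacian of $X=\Gamma\backslash\hh^{n+1}$.

\begin{theo}\label{th1}
Assume that $X$ is geometrically finite, of infinite volume, and that every parabolic
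subgroup of $\Gamma$ is conjugate to a lattice of translations in $\rr^n$. Then
\[R(\la)=(\Delta_X-\la(n-\la))^{-1}:L^2_{comp}(X)\to H^2_{loc}(X)\]
has a meromorphic continuation from $\{\Re\la>\frac n2\}$ to $\cc$, with polar parts of
finite rank.
\end{theo}

The poles are the resonances. As multiplicity one may take the rank of the residue or
that of the whole polar part, since we bound a quantity which dominates both.

\begin{theo}\label{th2}
Under the same assumptions, the number $N(R)$ of resonances in
$\{|\la-\frac n2|\leq R\}$, counted with multiplicity, satisfies
\[N(R)\leq CR^{n+1}+C.\]
\end{theo}

This contains the bound $CR^{n+2}+C$ of \cite{G} and answers the question of \cite{BG}
for this class of manifolds. The exponent is attained, for instance by $\hh^{n+1}$ with
$n$ odd \cite[Appendix]{GZ1}.

The proofs in \cite{G,GM,BG} glue model resolvents and then correct the result by
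solving away $N$ terms of the Taylor series of the error at infinity, so that the error
becomes compact on a weighted space. To count resonances, this iteration has to be
estimated uniformly in $N$. That calls for quasi-analytic cut-offs, a weight depending on
a further small parameter, and a new determinant for each $N$.

We make no correction. Let $\rho$ be a boundary defining function comparable to $x^2$ in
half-space coordinates. The error of the glued parametrix produces functions
$\rho^{\la/2+1}F$, where $F$ vanishes far out in the cusps and is holomorphic in $\rho$
near $\rho=0$. Applying the error again to such a function leads to integrals
$\int_0^\delta\rho^{\la-n/2}h(\rho)\,d\rho$ with $h$ holomorphic. These are continued
to all $\la$ by integrating over a circle instead. The error thus becomes a meromorphic
family of trace class operators on a fixed Hilbert space. Interior charts, regular charts
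and cusps of every rank are handled by the same formula. We do not discuss weighted
estimates or compact perturbations of the metric, which the method of \cite{G} also covers.

Several ingredients are borrowed. The variable $x^2$, and the cancellation of poles at
$\frac n2-\nn$ by zeros of $1/\Gamma$, appear in \cite{GZ2}. The operator $L_\la$ below is
the one used in Vasy's method \cite{V}. The idea of reaching the whole plane with
functions analytic at the boundary guides J\'ez\'equel's microlocal proof \cite{J} of the
sharp bound for analytic ends without cusps. Estimating determinants by Taylor expansion
of holomorphic functions is standard for transfer operators \cite{R,F}. That one gains a
power of $R$ because the model kernels solve the equation is a familiar principle in
resonance counting, compare \cite{CV,BG}, and the need for residues of rank $O(j^n)$ is
stressed in \cite{BG}. Our final summation over Fourier modes follows \cite{G}.

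We quote only the decomposition of $X$ into a compact part and cusps, the Green function
of $\hh^{n+1}$, and general facts on Fredholm families and determinants. Throughout,
\[s:=\la-\tfrac n2,\]
$\nn=\{1,2,\dots\}$, $\nn_0=\nn\cup\{0\}$, and $\xi^2:=\sum\xi_j^2$ for a complex vector
$\xi$. The letter $N$ denotes a number $\geq1$ with $|s|\leq N$. The constants $C,c>0$ may
change from line to line but do not depend on $N$ or $\la$.

\section{Geometry of the manifold}

\subsection{The model neighbourhoods}
Let $0\leq k\leq n$ and let $\Lambda$ be a lattice of rank $k$ in $\rr^k$. The associated
model is
\[X_\Lambda=(0,\infty)_x\x\rr^{n-k}_y\x(\rr^k/\Lambda)_z,\quad\text{with metric }
x^{-2}(dx^2+dy^2+dz^2).\]
For $k=0$ this is $\hh^{n+1}$. We use the coordinates $w=(v,y,z)$ with $v=x^2$. Adding
$\{v=0\}$ gives a manifold with boundary $\bar X_\Lambda$, which lies in
$X^\cc_\Lambda:=\cc\x\cc^{n-k}\x(\cc^k/\Lambda)$. The volume form is
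$\frac12v^{-n/2-1}dv\,dy\,dz$, and
\begin{equation}\label{conj}
\begin{gathered}
(\Delta-\la(n-\la))\,v^{\la/2}u=-v^{\la/2+1}L_\la u,\\
L_\la:=4v\pl_v^2+4(s+1)\pl_v+\sum_j\pl_{y_j}^2+\sum_j\pl_{z_j}^2 .
\end{gathered}
\end{equation}

Let $\Omega\subset S^n$ be the domain of discontinuity of $\Gamma$, and put
$\bar X=\Gamma\backslash(\hh^{n+1}\cup\Omega)$ and $B=\Gamma\backslash\Omega$.
Similarities and inversions are rational maps in $(v,y,z)$, so these coordinates make
$\bar X$ a smooth manifold with boundary $B$. By geometric finiteness
(\cite{Bow}, see also \cite[\S2]{GM}) and our assumption on the parabolic subgroups, $\bar X$
is the union of a compact set and finitely many disjoint closed cusp regions. Each of these is
isometric, boundary included, to a set $\{v+|y|^2\geq c\}\subset\bar X_\Lambda$ with $k\geq1$.

We can therefore cover $\bar X$ by finitely many open sets $U_i$, each identified with an
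open subset of a model $\bar X_i$ of rank $k_i$. They are the interiors of the cusp
regions, together with small balls and half-balls, for which $k_i=0$. Choose smooth
functions $\chi_i,\psi_i$ supported in $U_i$ such that
\begin{equation}\label{cut}
\sum_i\chi_i=1,\qquad \psi_i=1\text{ near }\supp\chi_i .
\end{equation}
We take them compactly supported if $k_i=0$, and equal to $1$ for large $v+|y|^2$
otherwise. Then $S_i:=\supp d\psi_i$ is compact in $\bar X$ and disjoint from $\supp\chi_i$.

\subsection{The collar}
Pushing $B$ slightly into $X$ and lifting gives a smooth $\Gamma$-equivariant map
$o:\Omega\to\hh^{n+1}$. To $(\rho,b)\in(0,1]\x\Omega$ associate the point at distance
$\frac12\log(1/\rho)$ from $o(b)$ on the geodesic ray from $o(b)$ to $b$. In a half-space
model, the unit inversion centred at $b$ turns this ray into a vertical one,
$(\alpha\rho^{-1/2},b+\beta)$, where $\alpha>0$ and $\beta\in\rr^n$ are smooth in $b$. Our
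point is thus
\begin{equation}\label{collar}
v=\frac{\alpha^2\rho}{(\alpha^2+\beta^2\rho)^2},\qquad
(y,z)=b+\frac{\rho\,\beta}{\alpha^2+\beta^2\rho}.
\end{equation}
Hence $(\rho,b)$ are coordinates on a neighbourhood of $B$ in $\bar X$. After shrinking
this neighbourhood we extend $\rho$ smoothly to $\bar X$, with $\rho>0$ in $X$.

Call a smooth function \emph{tame} if, near each point of $B$ in its domain, it extends to
a smooth function of $(\rho,b)\in\cc\x B$ which is holomorphic in $\rho$. By \eqref{collar},
in each chart the coordinates and $\log(v/\rho)$ are tame. So are the entries of the
Jacobian matrix of \eqref{collar} and of its inverse. Consequently $\pl_v,\pl_y,\pl_z$
preserve tameness. If $db$ is a fixed smooth positive density on $B$, the volume form near
$B$ is $\rho^{-n/2-1}J\,d\rho\,db$ with $J$ tame.

We may assume that $\chi_i$ and $\psi_i$ do not depend on $\rho$ near $B$, so that they are
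tame. Indeed, they are locally constant outside a compact set. It suffices to compose them with
$(\rho,b)\mapsto(\theta(\rho),b)$, where $0\leq\theta(\rho)\leq\rho$, $\theta=0$ near $0$,
and $\theta(\rho)=\rho$ outside a short interval. This preserves \eqref{cut}.

\subsection{The Hilbert space}
Fix a set $Z=Z_0\cup([0,\eps_0]\x B_0)$ containing all the $S_i$, with $Z_0\subset X$ and
$B_0\subset B$ compact. Let $0<\eps<\min(\eps_0,\min_{Z_0}\rho)$. This number is fixed in
\S\ref{par}, independently of $\la$ and $N$.

Let $\mc H$ be the space of $F\in L^2(Z)$, for a smooth positive density on $\bar X$, whose
restriction to $[0,\eps)\x B_0$ has an extension in $L^2(\{\rho\in\cc;|\rho|<\eps\}\x B_0)$
which is holomorphic in $\rho$. It is a Hilbert space, $\|F\|^2$ being the sum of the
squares of the two $L^2$ norms. We extend $F$ by zero outside $Z$ and set
\[I_\la F:=\rho^{\la/2+1}F.\]
For $\Re\la>n$, the map $I_\la:\mc H\to L^2(X)$ is bounded and injective.

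Both continuations below rest on a classical formula. If $h(t)=\sum h_jt^j$ is holomorphic
near $\{|t|\leq a\}$ and $\Re\sigma>0$, $\sigma\notin\zz$, then
\begin{equation}\label{loop}
\int_0^at^{\sigma-1}h(t)\,dt=\sum_{j\geq0}\frac{h_j\,a^{\sigma+j}}{\sigma+j}
=\frac1{e^{2\pi i\sigma}-1}\oint_at^{\sigma-1}h(t)\,dt .
\end{equation}
Here $\oint_a$ is taken over $|t|=a$, with $\arg t$ running from $0$ to $2\pi$. The
integral therefore continues meromorphically to $\sigma\in\cc$. Its only possible poles are
simple ones at $\sigma=-j$, $j\in\nn_0$, with residue $h_j$.

\section{Parametrix and estimates}

\subsection{The model resolvents}
Fix a model $X_\Lambda$ and let
$\Lambda^*=\{\omega\in\rr^k;\ \omega\cdot\Lambda\subset2\pi\zz\}$. For
$w,w'\in X_\Lambda^\cc$ and $\ell\in\Lambda$ put
\[r=v+v'+(y-y')^2,\qquad q_\ell=r+(z-z'+\ell)^2,\]
\[\mc D=\{(w,w');\ \Re q_\ell>2|vv'|^{1/2}\text{ for all }\ell\in\Lambda\}.\]
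The set $\mc D$ is open and contains every pair of distinct points of $\bar X_\Lambda$.

For $\Re\la>n$, the resolvent kernel of $X_\Lambda$ is the sum over $\Lambda$ of the Green
function of $\hh^{n+1}$. By the hypergeometric series for the latter
\cite[Lemma 2.1]{GZ2}, it equals $(vv')^{\la/2}G(\la;w,w')$, where
\[G=\frac{\pi^{-n/2}}2\sum_{\ell\in\Lambda}\sum_{j\geq0}
\frac{\Gamma(\la+2j)}{j!\,\Gamma(s+1+j)}\,(vv')^j\,q_\ell^{-\la-2j}.\]
Introduce the entire function
$\Phi_s(\zeta)=\sum_{j\geq0}\zeta^j/(j!\,\Gamma(s+1+j))$. Euler's integral for
$\Gamma(\la+2j)$ gives
\[G=\int_0^\infty g\,dt,\qquad
g=\frac{\pi^{-n/2}}2\,t^{\la-1}\Phi_s(t^2vv')\sum_{\ell\in\Lambda}e^{-tq_\ell}.\]
By Poisson summation $g=\sum_{\omega\in\Lambda^*}g_\omega$, where for a constant $c_\Lambda$
\[g_\omega=c_\Lambda\,t^{\la-\frac k2-1}\Phi_s(t^2vv')\,
e^{-tr-\frac{|\omega|^2}{4t}+i\omega\cdot(z-z')}.\]

We call a kernel \emph{admissible} if it is holomorphic in $(\la,w,w')$ and if, whenever
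$s=-m$ with $m\in\nn$, it is divisible by ${v'}^m$. The basic example is $\Phi_s(t^2vv')$,
because $1/\Gamma(1-m+j)=0$ for $j<m$. Differential operators act on kernels in the
variable $w$.

\begin{prop}\label{model}
\textup{(i)} $G$ extends meromorphically to $\cc\x\mc D$, and $L_\la G=0$. It is admissible
away from the points $\la=\frac k2-j$, $j\in\nn_0$. Near such a point it differs from an
admissible kernel by $p_j/(\la-\frac k2+j)$, where $p_j$ is admissible and is, as a function
of $w$, a polynomial of degree at most $2j$ in $(v,y)$.

\textup{(ii)} The operator $L^2_{comp}(X_\Lambda)\to L^2_{loc}(X_\Lambda)$ with kernel $G$
is meromorphic in $\cc$, with the same polar parts.

\textup{(iii)} If $|s|\leq N$ and $\dist(\la,\frac12\zz)\geq\frac14$, then
$G=G_*+\sum_{0<|\omega|\leq N}G_\omega$. Each term is holomorphic on $\mc D$ and
annihilated by $L_\la$, and $\pl_zG_\omega=i\omega G_\omega$. On each compact subset of $\mc D$,
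\[|G_*|\leq C^N,\qquad |G_\omega|\leq C^N(N/|\omega|)^{4N}.\]
\end{prop}

\begin{proof}
Hankel's formula for $1/\Gamma$ gives
$\Phi_s(\zeta)=\frac1{2\pi i}\int e^{\tau+\zeta/\tau}\tau^{-s-1}d\tau$. We take the contour
made of the circle of radius $N+|\zeta|^{1/2}$ and the two sides of the negative axis outside
it. There $|\zeta/\tau|\leq|\zeta|^{1/2}$. Using $\int_1^\infty u^{N-1}e^{-Nu}du\leq1$ on the
two half-lines, we get for $|s|\leq N$
\begin{equation}\label{hankel}
|\Phi_s(\zeta)|\leq C^N(N+|\zeta|^{1/2})^{-\Re s}e^{2|\zeta|^{1/2}}.
\end{equation}
For bounded $v,v'$ and $0\leq\arg t\leq2\pi$ it follows that
\[|t^s\Phi_s(t^2vv')|\leq C^N\Big(\frac{|t|}N+\frac N{|t|}\Big)^Ne^{2|t||vv'|^{1/2}}.\]
On a compact subset of $\mc D$ this implies
\begin{align}
\int_N^\infty|g|\,dt&\leq C^N,\label{e1}\\
\int_0^N|g_\omega|\,dt&\leq C^N(N/|\omega|)^{4N}e^{-|\omega|}&&(\omega\neq0),\label{e2}\\
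\oint_N|g_\omega|\,|dt|&\leq C^N&&(|\omega|\leq N).\label{e3}
\end{align}
Indeed, \eqref{e3} is immediate. For \eqref{e1}, we have
$|g|\leq C^N(t/N)^Nt^{n/2}e^{-ct}$ when $t\geq N$, by the definition of $\mc D$, and
$(t/N)^N\leq C^Ne^{ct/2}$. For \eqref{e2}, when $t\leq N$ we have
$|g_\omega|\leq C^N(N/t)^{2N}e^{-|\omega|^2/4t+C|\omega|}$, and
\[(N/t)^{2N}e^{-|\omega|^2/8t}\leq(4N/|\omega|)^{4N},\qquad
e^{-|\omega|^2/8N+C|\omega|}\leq C^Ne^{-|\omega|}.\]

(i) As in Riemann's treatment of $\zeta$, split the integral:
\begin{equation}\label{split}
G=\int_N^\infty g\,dt+\sum_{\omega\neq0}\int_0^Ng_\omega\,dt+\int_0^Ng_0\,dt.
\end{equation}
By \eqref{e1} and \eqref{e2}, the first two terms are admissible in $|s|<N$. Apply
\eqref{loop} to the third, with $\sigma=\la-\frac k2$ and
$h(t)=c_\Lambda\Phi_s(t^2vv')e^{-tr}=:\sum_jp_jt^j$. Since $N$ is arbitrary, this gives the
continuation and its stated form.

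Next, $\zeta\Phi_s''+(s+1)\Phi_s'=\Phi_s$. With $\zeta=t^2vv'$, it follows that
$L_\la$ and $-4\pl_t\circ t^2$ both send $t^{\la-1}\Phi_se^{-tq_\ell}$ to
$4t^\la\big((tq_\ell-\la-1)\Phi_s-2\zeta\Phi_s'\big)e^{-tq_\ell}$. Summing over $\ell$ and
taking Fourier components in $z$, we obtain
\begin{equation}\label{heat}
L_\la g=-4\pl_t(t^2g),\qquad L_\la g_\omega=-4\pl_t(t^2g_\omega).
\end{equation}
Thus $L_\la G=0$ for $\Re\la>n$, and hence for all $\la$.

(ii) The definition of $\mc D$ was used only in \eqref{e1}, so the last two terms of
\eqref{split} are smooth across the diagonal. For $w,w'$ in a compact subset of $X_\Lambda$
and $t\geq N$, \eqref{hankel} gives $|g|\leq C^Nt^{n/2-1}e^{-ct\dist(w,w')^2}$. The first
term of \eqref{split} is therefore $O(\dist(w,w')^{-n})$, uniformly in $|s|\leq N$. This is
integrable in dimension $n+1$, and Schur's test applies.

(iii) Let $\kappa=(e^{2\pi i(\la-k/2)}-1)^{-1}$, which is bounded for the $\la$ considered.
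For $0<|\omega|\leq N$ put
\[G_\omega=\int_0^Ng_\omega\,dt-\kappa\oint_Ng_\omega\,dt.\]
By \eqref{heat} we have $L_\la G_\omega=0$, because the boundary terms at $t=N$ cancel. By
\eqref{split} and \eqref{loop}, what remains of $G$ is
\[G_*=\int_N^\infty g\,dt+\sum_{|\omega|>N}\int_0^Ng_\omega\,dt
+\kappa\sum_{|\omega|\leq N}\oint_Ng_\omega\,dt.\]
The bounds now follow from \eqref{e1}--\eqref{e3}.
\end{proof}

The next lemma will control both the ranks of the residues and the singular values.

\begin{lem}\label{jets}
Let $l\in\nn$. At any point of $X_\Lambda^\cc$, the Taylor polynomials of degree $<l$ of
local holomorphic solutions of $L_\la u=0$ form a space of dimension at most $2l^n$. For
solutions which also satisfy $\pl_zu=i\omega u$, the dimension is at most $2l^{n-k}$.
\end{lem}

\begin{proof}
Single out one of the variables $y_j,z_j$. The equation expresses the second derivative in
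this variable through derivatives of order at most $2$ in the others. The Taylor polynomial is
thus determined by its terms of degree at most $1$ in this variable, and there are at most
$2l^n$ of these. If $u=e^{i\omega\cdot z}u_0(v,y)$, the same argument applies to $u_0$ when
$k<n$. When $k=n$, $u_0$ solves an ordinary differential equation of second order.
\end{proof}

\subsection{The parametrix}\label{par}
Let $R_i(\la)$ be the resolvent of $X_i$, and let $G^i$ and $\mc D_i$ be the corresponding
kernel and domain. For $\Re\la>n$ define, on $L^2(X)$,
\[Q(\la)=\sum_i\psi_iR_i(\la)\chi_i,\qquad K(\la)=\sum_i[\Delta_X,\psi_i]R_i(\la)\chi_i.\]
By \eqref{cut} we have $(\Delta_X-\la(n-\la))Q(\la)=1+K(\la)$. Since $X$ is complete, this gives
\begin{equation}\label{RKQ}
R(\la)(1+K(\la))=Q(\la).
\end{equation}
The hyperbolic gradient and Laplacian of $\psi_i$ are bounded. By the spectral theorem,
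$\|R_i(\la)\|+\|\nabla R_i(\la)\|\to0$ as $\la\to+\infty$. We can therefore fix
\begin{equation}\label{base}
\la_0\in\tfrac14+\nn,\quad\la_0>n,\quad\text{with }\|K(\la_0)\|_{L^2\to L^2}<1.
\end{equation}
In the coordinates of $U_i$ set
\[A_i(\la)=v^{-\la/2}R_i(\la)\chi_i,\qquad T_i(\la)=-(v/\rho)^{\la/2+1}[L_\la,\psi_i].\]
Then $T_i(\la)$ is a first order differential operator with tame coefficients supported in
$S_i$, and \eqref{conj} gives
\begin{equation}\label{fact}
Q(\la)=\sum_i\psi_iv^{\la/2}A_i(\la),\qquad K(\la)=I_\la\sum_iT_i(\la)A_i(\la).
\end{equation}

We now choose complex neighbourhoods. We know that $S_i\x\supp\chi_i\subset\mc D_i$. Also
$(w,w')\in\mc D_i$ when $w$ stays in a compact subset of $X_i^\cc$ and $w'\in\bar X_i$ has
$v'+|y'|^2$ large. Cover $S_i$ by finitely many open balls of $X_i^\cc$ of small radius $\eta$,
centred on $S_i$. Let $W_i$ be the union of the concentric balls of radius $4\eta$, and let $V_i$
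be a small compact neighbourhood of $Z\cap\supp\chi_i$ in $X_i^\cc$. By compactness we can
arrange that
\[\overline{W_i}\x(V_i\cup\supp\chi_i)\subset\mc D_i .\]
Finally fix $\eps$ so small that the following hold for $|\rho|\leq\eps$:
\begin{itemize}
\item the cut-offs are independent of $\rho$ for $b$ near $B_0$;
\item for $b\in B_0\cap\supp\psi_i$, the coordinates, $\log(v/\rho)$, $J$ and the
coefficients of $[L_\la,\psi_i]$ (which are affine in $\la$) are holomorphic in $\rho$;
\item the point $(\rho,b)$ lies in $V_i$ if $b\in B_0\cap\supp\chi_i$, and in one of the balls
of radius $\eta$ if $b\in S_i$.
\end{itemize}

Let $\mc O_i$ be the Banach space of bounded holomorphic functions on $W_i$. Then
$T_i(\la):\mc O_i\to\mc H$ is an entire family. Suppose that $u\in\mc O_i$ vanishes to order
$l\geq0$ at the centres of the balls. By the Schwarz lemma $|u|\leq2^{-l}\|u\|$ on the balls of
radius $2\eta$, so Cauchy's estimates give
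\begin{equation}\label{schwarz}
\|T_i(\la)u\|_{\mc H}\leq C^N2^{-l}\|u\|_{\mc O_i},\qquad|s|\leq N.
\end{equation}

\begin{prop}\label{cont}
Consider $A_i(\la)$ on $L^2_{comp}(X)$ and $A_i(\la)I_\la$ on $\mc H$, with values either in
$\mc O_i$ or in $L^2_{loc}(X_i)$. These families extend meromorphically to $\cc$. Their poles
are simple and lie at the points $\frac{k_i}2-j$, $j\in\nn_0$, with residues of rank at most
$2(2j+1)^n$.
\end{prop}

\begin{proof}
Let $F\in\mc H$, $\Re\la>n$ and $0<\delta\leq\eps/2$. Separating the region $\rho\leq\delta$,
we have
\begin{equation}\label{key}
A_i(\la)I_\la F(w)=A_i(\la)\big(1_{\rho>\delta}I_\la F\big)(w)
+\int_0^\delta\rho^sh(\la,w,\rho)\,d\rho,
\end{equation}
where
\[h(\la,w,\rho)=\int_{B_0}G^i\big(\la;w,(\rho,b)\big)\,
\big[(v/\rho)^{\la/2}\chi_iJF\big](\rho,b)\,db.\]
For $w\in W_i$ take $\delta=\eps/2$. For $w$ in a given compact subset of $X_i$, take $\delta$
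so small that $(w,(\rho,b))\in\mc D_i$ whenever $|\rho|\leq2\delta$ and
$b\in B_0\cap\supp\chi_i$. In both cases $h$ is holomorphic in $|\rho|<2\delta$, and
\eqref{loop} with $\sigma=s+1$ continues the last term of \eqref{key} as a meromorphic family
of bounded operators.

This step could create poles at $s=-m$, $m\in\nn$. But if $G^i$ is replaced by any
admissible kernel, then $h$ is divisible by $\rho^m$ at $s=-m$, because $v$ is divisible by
$\rho$. The residue, which is the coefficient of $\rho^{m-1}$, is then zero. So admissible
kernels give holomorphic families.

The function $1_{\rho>\delta}I_\la F$ is entire in $\la$ with values in $L^2_{comp}(X)$, and on
this space $A_i(\la)$ is continued directly by Proposition \ref{model}(i),(ii). That
proposition therefore shows that all four families have at most simple poles, at the points
$\frac{k_i}2-j$, and that the ranges of the residues consist of polynomials of degree at most
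$2j$.

These polynomials are annihilated by $L_{k_i/2-j}$. Indeed, for $f\in L^2_{comp}(X)$ or
$f=I_\la F$, the function $L_\la A_i(\la)f$ equals $-v^{-\la/2-1}\chi_if$ on $X_i$ and $0$ on
$W_i$, so it has no pole. Lemma \ref{jets} now bounds the ranks.
\end{proof}

\subsection{The determinant}
Define the meromorphic family
\[\mc K(\la)=\sum_iT_i(\la)A_i(\la)I_\la:\ \mc H\to\mc H .\]
By \eqref{fact},
\begin{equation}\label{inter}
K(\la)I_\la=I_\la\mc K(\la)\qquad\text{for }\Re\la>n.
\end{equation}

\begin{prop}\label{det}
The family $\mc K(\la)$ is meromorphic in the trace class. The function
$D(\la)=\det(1+\mc K(\la))$ satisfies $D(\la_0)\neq0$ and
\[\log|D(\la)|\leq CN^{n+1}\qquad\text{if }|s|\leq N,\quad
\dist(\la,\tfrac12\zz)\geq\tfrac14.\]
\end{prop}

\begin{proof}
Let $|s|\leq N$. Let $A:\mc H\to\mc O_i$ have norm at most $M$, where $M\geq1$, and satisfy
$L_\la A=0$. Put $d=n$ in general, and $d=n-k_i$ if also $\pl_zA=i\omega A$.
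By Lemma \ref{jets}, the $F$ for which $AF$ vanishes to order $l$ at all the centres form a
subspace of codimension at most $Cl^d$.

Let $\nu(\tau)$ be the number of singular values of $T_i(\la)A$ greater than $\tau$. By
\eqref{schwarz} and the min-max principle, there is an integer $1\leq l_0\leq C(N+\log M)$ such
that $\nu(2^{l_0})=0$ and $\nu(2^{l_0-l})\leq Cl^d$ for all $l\geq1$. So $T_i(\la)A$ is of trace
class, with trace norm at most $C2^{l_0}$, and
\begin{equation}\label{piece}
\begin{split}
\log\det(1+|T_i(\la)A|)=\int_0^\infty\frac{\nu(\tau)}{1+\tau}\,d\tau
&\leq C\sum_{l\geq1}l^d\min(1,2^{l_0-l})\\
&\leq C(N+\log M)^{d+1}.
\end{split}
\end{equation}
In particular $\mc K(\la)$, multiplied by $\la-\la_1$ near a pole $\la_1$, is locally bounded
in trace norm. Hence it is meromorphic in that norm. By \eqref{base}, \eqref{inter} and the
injectivity of $I_{\la_0}$, the operator $1+\mc K(\la_0)$ is injective. Thus $D(\la_0)\neq0$.

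Now let $\dist(\la,\frac12\zz)\geq\frac14$. Take $\delta=\eps/2$ in \eqref{key}, write the
last integral as $(e^{2\pi is}-1)^{-1}\oint_\delta$, and decompose $G^i$ by
Proposition \ref{model}(iii). Only points $(w,w')\in\overline{W_i}\x V_i$ occur. This writes
$A_i(\la)I_\la$ as a sum of operators $A$ of the kind just considered. One has $d=n$ and $M=C^N$.
The others, one for each $0<|\omega|\leq N$, have $d=n-k_i$ and $M=C^N(N/|\omega|)^{4N}$.

For trace class operators one has Weyl's inequality $|\det(1+P)|\leq\det(1+|P|)$ and the
inequality $\det(1+|P+P'|)\leq\det(1+|P|)\det(1+|P'|)$, see \cite{SS}. With \eqref{piece} they give
\[\log|D(\la)|\leq CN^{n+1}+C\sum_i\ \sum_{0<|\omega|\leq N}
N^{n-k_i+1}\Big(1+\log\frac N{|\omega|}\Big)^{n+1}.\]
Here $\omega$ runs through a lattice of rank $k_i$. The last factor is at most
$C(N/|\omega|)^{1/2}$, whose sum over $0<|\omega|\leq N$ is at most $CN^{k_i}$.
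\end{proof}

\section{Bounds on resonances}

The family $\mc K(\la)$ is compact, its polar parts have finite rank, and $1+\mc K(\la_0)$ is
invertible. Under these conditions the theory of Gohberg and Sigal (\cite{GS}, see also
\cite[Appendix C]{DZ}) gives the following. The inverse $(1+\mc K(\la))^{-1}$ is meromorphic in
$\cc$, with polar parts of finite rank. Near any $\la_1\in\cc$,
\begin{equation}\label{GS}
1+\mc K(\la)=E_1(\la)\Big(\Pi_0+\sum_{j=1}^p(\la-\la_1)^{n_j}\Pi_j\Big)E_2(\la).
\end{equation}
Here $E_1,E_2$ are holomorphic and invertible, $n_j\in\zz$, and the $\Pi_j$ are mutually
disjoint projections with sum $1$, of rank one for $j\geq1$. Moreover $\sum n_j$ is the trace
of the residue of $(1+\mc K)^{-1}\pl_\la\mc K$ at $\la_1$, that is, the order $\ord_{\la_1}D$.

\begin{proof}[Proof of Theorem \ref{th1}]
For $\la$ near $\la_0$, \eqref{RKQ} and \eqref{inter} give
$R(\la)I_\la=Q(\la)I_\la(1+\mc K(\la))^{-1}$. Insert this in $R=Q-RK$ and use \eqref{fact}. On
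$L^2_{comp}(X)$ we obtain
\begin{equation}\label{final}
R(\la)=Q(\la)-\big(Q(\la)I_\la\big)\,(1+\mc K(\la))^{-1}\,\Big(\sum_iT_i(\la)A_i(\la)\Big).
\end{equation}
By Proposition \ref{cont}, the right side is meromorphic in $\cc$ as a family
$L^2_{comp}(X)\to L^2_{loc}(X)$, with polar parts of finite rank. The identity
$\Delta_XR(\la)=1+\la(n-\la)R(\la)$ persists under continuation. By elliptic regularity we may
therefore replace $L^2_{loc}$ by $H^2_{loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $\la_1\in\cc$. For a meromorphic family $P(\la)$, let $\deg P$ be the dimension of the space
of polar parts at $\la_1$ of $P(\la)f(\la)$, as $f$ runs over holomorphic germs. For a simple
pole this is the rank of the residue. Directly from the definition, $\deg(P+P')$ and $\deg(PP')$
are at most $\deg P+\deg P'$.

The residues of the functions $R(\la)f(\la)$ fill the sum of the ranges of the singular Laurent
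coefficients of $R$. So $\deg R$ dominates the multiplicity $m(\la_1)\geq0$. By \eqref{GS},
\[\deg(1+\mc K)^{-1}=\sum_{n_j>0}n_j=\ord_{\la_1}D+\deg\mc K.\]
Together with \eqref{final} and Proposition \ref{cont}, this yields
\[m(\la_1)\leq\ord_{\la_1}D+
\begin{cases}C(1+|\la_1|)^n&\text{if }\la_1\in\frac12\zz,\\ 0&\text{otherwise.}\end{cases}\]

Let $N\geq\la_0$ be an integer. By the last inequality there is a positive integer $M\leq CN^n$
such that
\[D(\la)\sin^M(2\pi\la)\]
is holomorphic in $|\la-\la_0|\leq2N$ and vanishes at each resonance there to an order at least
its multiplicity. Since $\la_0\in\frac14+\nn$, its value at the centre is $D(\la_0)\neq0$,
whatever $N$ is. For the same reason the circle $|\la-\la_0|=2N$ stays at distance at least
$\frac14$ from $\frac12\zz$. On this circle $|s|\leq3N$, so by Proposition \ref{det} the function
is bounded there by $e^{CN^{n+1}}$. By Jensen's formula it has at most $CN^{n+1}$ zeros in
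$|\la-\la_0|\leq N$. Taking $N=\lceil R+\la_0\rceil$ proves the theorem.
\end{proof}

\end{document}
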